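\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\Tr{\mathrm{Tr}}
\def\Re{\mathrm{Re}}
\def\Im{\mathrm{Im}}
\def\ve{\varepsilon}
\def\lap{\preccurlyeq}

\begin{document}
\title{Superfluid hydrodynamics of a dilute Bose gas at positive temperature.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the compressible Euler equations for the condensate of a three-dimensional Bose gas from the $N$-body Schr\"odinger equation, at any fixed fraction of the critical temperature. The box may exceed the healing length by a small power of $N$, and no ergodic hypothesis is made. The proof establishes an approximate Liouville equation for the phase-space distribution of the low modes and follows it along a truncated Gross-Pitaevskii flow.
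\end{abstract}

\noindent{\footnotesize{\it Keywords}: Bose gas, positive temperature, Euler equations, Husimi measures, Liouville equation.}

\section{Introduction}
Below its critical temperature a Bose gas consists of a condensate and a thermal cloud, each holding a positive fraction of the particles. The two-fluid theory of Tisza and Landau predicts that on large scales the condensate moves as an inviscid fluid, without friction against the cloud. The published derivations of effective dynamics that come closest to this prediction are of three kinds.
\begin{description}
\item[(i)] For completely condensed states, one obtains the Gross-Pitaevskii equation \cite{ESY,Pi,BOS} and, in a joint semiclassical limit, the compressible Euler equations \cite{CSWZ}.
\item[(ii)] At temperatures of the order of the critical one, the dynamics has been treated for mean-field interactions, after the release of a trap \cite{CDS} and at the level of equilibrium time correlations \cite{FKSS,NZZ}.
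\item[(iii)] For fermions, the Euler equations at positive temperature have been derived under ergodicity and cutoff hypotheses \cite{NY}.
\end{description}
Equilibrium properties of the dilute gas at positive temperature are much better understood \cite{Se,DSY,DS}. Our purpose is to derive the Euler equations for the condensate in the presence of a macroscopic thermal cloud.

We consider $N$ bosons on the unit torus $\T^3$, with Hamiltonian
\begin{equation}\label{HN}
H_N=\sum_{i=1}^N\big(-\Delta_i+gU(x_i)\big)+\sum_{i<j}V_N(x_i-x_j),\qquad V_N(x)=\ve^{-2}V(x/\ve),\quad \ve=\frac gN .
\end{equation}
Bounded $g$ is the Gross-Pitaevskii regime. We are interested in $g\to\infty$, where the healing length $\hbar:=g^{-1/2}$ is small compared with the box and sound crosses the box in a time of order $\hbar$. Theorem \ref{main} states that on this time scale the density and velocity of the condensate solve
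\begin{equation}\label{euler}
\partial_\tau\rho+\mathrm{div}(\rho v)=0,\qquad \partial_\tau v+v\cdot\nabla v+2\nabla(\rho+U)=0,\qquad \tau=t/\hbar,
\end{equation}
while the thermal cloud does not move. It holds for $g\le N^\kappa$, where $\kappa>0$ is an absolute constant.

There are two difficulties. First, the cloud carries an energy of order $N^{5/3}$, whereas the flow has an energy of order $gN$. The energy estimates available at zero temperature therefore say nothing about the flow. Second, a direct stability estimate for the Gross-Pitaevskii equation loses a factor $e^{Cgt}$. At $t\sim\hbar$ this allows only logarithmic values of $g$.

We deal with the first difficulty by propagating an operator inequality between the state and the Gibbs state. We deal with the second by transporting an almost conserved modulated energy. We never need the free energy of the interacting gas to precision $o(gN)$.

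Several ingredients are borrowed. The passage from the quantum dynamics to a Liouville equation on phase space, which is then solved along the classical flow, is the technique of \cite{AN,Li}; we need a quantitative form of it. Comparing the state with the ideal gas through relative entropy and coherent states goes back to \cite{Se}, see also \cite{LNR}. Correcting observables by the scattering solution is standard in the Gross-Pitaevskii regime \cite{ESY,BOS,BBCS}. Here the corrector has to depend on the momentum of the thermal collision partner. The classical part combines the $I$-method \cite{CKSTT} with the modulated energy of \cite{Br,LZ}.

\bigskip\noindent
\emph{Overview:} The result is stated in Section \ref{s2}, and a priori bounds are proved in Section \ref{s3}. The proof then has three steps: a commutator computation in Section \ref{s4}, the Liouville equation in Section \ref{s5}, and its integration in Section \ref{s6}. Appendix \ref{sA} concerns the initial state and Appendix \ref{sB} the modulated energy.

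\section{Preliminaries and results}\label{s2}
\textit{General framework:} We write $\T^3=(\R/\mathbb Z)^3$, $D=-i\nabla$, $e_k(x)=e^{ik\cdot x}$ for $k\in2\pi\mathbb Z^3$, and $H^0=\sum_i D_i^2$. The operator \eqref{HN} acts on symmetric functions. We make three assumptions.

\medskip\noindent
{\bf (A1)} \textit{$U\in C^\infty(\T^3,\R)$. The potential $V\in C_c^\infty(\R^3)$ is radial and non-negative, with scattering length $1/(8\pi)$.}

\medskip\noindent
Thus the solution $f$ of $-2\Delta f+Vf=0$ with $f\to1$ at infinity satisfies $\int Vf=1$. Any nonzero $V$ can be so normalized by rescaling $\ve$.

\medskip\noindent
{\bf (A2)} \textit{The temperature is $T=\beta^{-1}=\theta\cdot4\pi(N/\zeta(3/2))^{2/3}$, with $0<\theta<1$ fixed.}

\medskip\noindent
The ideal gas then has condensate fraction $m=1-\theta^{3/2}$.

\medskip\noindent
{\bf (A3)} \textit{$(\rho,v)$ is a smooth solution of \eqref{euler} on $[0,\tau_*]\times\T^3$. Its data are $\rho_0>0$, with $\int\rho_0=m$, and $v_0=2\nabla\varphi_0$, with $\varphi_0\in C^\infty(\T^3,\R)$.}

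\bigskip\noindent
\textit{The initial state:} Let $\psi=(\rho_0/m)^{1/2}e^{i\varphi_0/\hbar}$, multiplied by a constant phase so that $\int\psi\ge0$. The reflection
\[
W=1-2|\psi_+\rangle\langle\psi_+|,\qquad \psi_+=\frac{1+\psi}{\|1+\psi\|_2},
\]
exchanges the constant function with $-\psi$. We start from the canonical Gibbs state of the ideal gas, with its condensate moved into $\psi$:
\begin{equation}\label{init}
\Gamma_N=Z_0^{-1}\,W^{\otimes N}e^{-\beta H^0}W^{\otimes N},\qquad Z_0=\Tr\, e^{-\beta H^0}.
\end{equation}
Let $\gamma_N(\tau)$ be the one-particle density matrix of $e^{-i\hbar\tau H_N}\Gamma_Ne^{i\hbar\tau H_N}$, normalized to trace one. Set
\[
\gamma^{th}_N=\frac1N\sum_{k\ne0}\frac{|e_k\rangle\langle e_k|}{e^{\beta k^2}-1}.
\]

\subsection{Results}
\begin{thm}\label{main}
There is an absolute constant $\kappa>0$ with the following property. Assume {\rm(A1)--(A3)} and $1\le g\le N^\kappa$. For $N$ large and each $\tau\in[0,\tau_*]$ there is a non-negative finite rank operator $\gamma^c_N(\tau)$ such that
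\begin{gather}
\Tr\big|\gamma_N(\tau)-\gamma_N^{th}-\gamma_N^c(\tau)\big|\le CN^{-\kappa},\label{res1}\\
\sum_{j=1}^3\Tr\big[(\hbar D_j-\tfrac12v_j)\,\gamma^c_N(\tau)\,(\hbar D_j-\tfrac12v_j)\big]+\int_{\T^3}\big(\gamma_N^c(\tau;x,x)-\rho(\tau,x)\big)^2dx\le \frac Cg.\label{res2}
\end{gather}
The constant $C$ does not depend on $N$, $g$ or $\tau$.
\end{thm}

\begin{remarks}\ \\
1) Let $g\to\infty$. Then the particle density converges in $L^1$ to $\rho+\theta^{3/2}$. The Wigner transform of $\gamma_N(\tau)$ at scale $\hbar$ converges vaguely to $\rho(\tau,x)\,\delta(\xi-v(\tau,x)/2)$, because the thermal momenta are much larger than $1/\hbar$.\\
2) The pressure involves the scattering length of $V$ and not its integral, although \eqref{init} has no short-range correlations.\\
3) The exponent $\kappa$ is small and we do not optimize it. The cloud is collisionless in this range, so we obtain the superfluid equations with the normal component at rest, not the full two-fluid system.\\
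4) Proposition \ref{gronwall} applies to all states dominated by a suitable multiple of the Gibbs state. We verify that the initial modulated energy is small only for \eqref{init}, not for interacting Gibbs states.
\end{remarks}

\subsection{Notation}
Let $\eta>0$ be a small absolute constant, fixed in Section \ref{s6}. We put $\kappa=\eta^4$ and
\begin{gather*}
\lambda=N^{\eta^3},\quad K_0=N^{\eta^2},\quad K_1=N^{\eta},\quad K_2=N^{1/10},\quad K=N^{1/3+\eta},\\
\ell=N^{-2/5},\qquad s=\beta\lambda N\asymp\lambda N^{1/3}.
\end{gather*}
We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of $N,g,t$. We write $X\lap Y$, or $X=O_*(Y)$, if $|X|\lesssim N^{C\eta}Y$ with an absolute constant $C$. Thus $g,\lambda,K_1\lap1$ and $\ve\lap1/N$.

Fix a smooth radial $\chi$ with $0\le\chi\le1$, equal to $1$ on the unit ball and supported in the ball of radius $2$. Let
\[
P=\chi(D/K),\qquad Q=1-P,\qquad I=\chi(D/K_0),\qquad \Pi_j=1(|D|\le K_j).
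\]
On $\T^3$ put $\Lambda_r(x)=r^{-3}(1+|x|/r)^{-4}$ and $\Lambda=\Lambda_{1/K}$. Then $\Lambda_r*\Lambda_{r'}\lesssim\Lambda_{\max(r,r')}$. By Poisson summation, a Fourier multiplier $a(q)$ supported in $|q|\le2K$, with $|\partial^\alpha a|\le C_\alpha AK^{-|\alpha|}$ for all $\alpha$, has a kernel bounded by $CA\Lambda$.

\bigskip\noindent
\textit{The Husimi measures:} Let $a_k,a_k^*$ be the annihilation and creation operators. To a state we associate the random function $u=\sum_{|k|\le2K}u_ke_k$ whose law is the Husimi measure of the modes $|k|\le2K$, scaled so that $u_k$ corresponds to $a_k/\sqrt N$. We use the following standard properties.

The law of $u$ is the outcome of a quantum measurement. The expectation of a normally ordered polynomial in $a_k/\sqrt N$, $a_k^*/\sqrt N$ is the mean of the same polynomial in $u_k,\bar u_k$, Wick ordered with respect to the covariance $N^{-1}\delta_{kk'}$. Finally, the variables $N|u_k|^2$ are obtained by sampling the occupation numbers $n_k$ and then independent Gamma variables of shape $n_k+1$. In particular, for an $N$-particle state each fixed moment of $\|u\|_2$ is $O_*(1)$, and each fixed moment of $\|\Pi_2u\|_2$ is bounded.

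\section{A priori estimates on the quantum dynamics}\label{s3}
Let $G=Z^{-1}e^{-\beta H_N}$ be the canonical Gibbs state. Let $G_0$ be the grand canonical ideal Gibbs state with one-particle energies $k^2+1$, and let $Z_{gc}$ be its partition function.

\begin{dfn}
An $N$-particle state $\Gamma$ is admissible if $\Gamma\le e^{C_0s}G$, with $C_0$ independent of $N$.
\end{dfn}
Admissibility is preserved by the dynamics. Hence the bounds of this section hold uniformly in time. Below, $\Gamma$ is admissible and $\langle\cdot\rangle$ is its expectation.

\begin{lm}\label{entropy}
We have $Z\ge e^{-Cs}Z_{gc}$ and
\[
S(\Gamma|G_0)\lesssim s,\qquad \langle V_N(x_1-x_2)\rangle\lap N^{-1},\qquad \langle D_1^2\,1(|D_1|\ge K)\rangle\lap1 ,
\]
where $S(\cdot|\cdot)$ denotes the relative entropy.
\end{lm}
\begin{proof}
By the Peierls-Bogoliubov inequality and \eqref{marg}, $Z\ge Z_0e^{-C\beta gN}$. By \eqref{ideal}, $Z_0\gtrsim\beta Z_{gc}$. This proves the first claim.

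Operator monotonicity of the logarithm gives $S(\Gamma|G)\le C_0s$. Moreover
\[
S(\Gamma|G_0)+\beta\Big\langle\sum_{i<j}V_N(x_i-x_j)\Big\rangle=S(\Gamma|G)+\beta N-\beta g\Big\langle\sum_iU(x_i)\Big\rangle+\log\frac{Z_{gc}}Z\lesssim s .
\]
Both terms on the left are non-negative, which gives the next two bounds.

Let $B=\frac\beta2\sum_iD_i^21(|D_i|\ge K)$. The Gibbs variational principle gives $\langle B\rangle\le S(\Gamma|G_0)+\log\Tr[G_0e^B]$. The last term is bounded since $\beta K^2\gtrsim N^{2\eta}$.
\end{proof}

\subsection{Positions of the particles}
\begin{lm}\label{positions}
Let $\mathcal W=\sum_{j\ge2}\ve(|x_1-x_j|+\ve)^{-1}1(|x_1-x_j|\le3\ell)$. Then
\[
\langle\Lambda_r(x_1-x_2)\rangle\lap1\quad(\ell\le r\le1),\qquad\qquad \langle\mathcal W^2\rangle\lap N^{-1/15}.
\]
\end{lm}
\begin{proof}
Since $V\ge0$, the Feynman-Kac formula bounds the kernel of $e^{-\beta H_N}$ by $e^{C\beta gN}$ times the kernel of $e^{-\beta H^0}$. This persists after summing over permutations. By Lemma \ref{entropy}, an event concerning the positions therefore has $\Gamma$-probability at most $e^{C_1s}$ times its $G_0$-probability. So we may discard events of $G_0$-probability $e^{-C_2s}$, for a large constant $C_2$.

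The state $G_0$ is a Gaussian mixture of coherent states. Hence its positions form a Poisson process of random intensity $|\phi|^2$, where $\phi$ is the complex Gaussian field with covariance $(e^{\beta(D^2+1)}-1)^{-1}$ \cite{Ma}. The pointwise variance of $\phi$ is $O(N)$. Its covariance is at most $T(D^2+1)^{-1}$, so it has norm $O(T)$ from $L^{6/5}$ to $L^6$. By Gaussian concentration we may assume
\[
\|\phi\|_6^2\lesssim N+Ts\lesssim\lambda N .
\]
Condition on such a $\phi$. By H\"older's inequality, a ball of radius $r_0=N^{-1/3}$ has intensity $O(s)$. By the Poisson tail bound, we may assume the event $\mathcal A$ that every such ball contains at most $C_3s$ points.

Let $X_r$ be the number of ordered pairs at distance at most $r$, where $\ell\le r\le r_0$. Its conditional mean satisfies $\mu\lesssim r^3\|\phi\|_4^4\lesssim\lambda^2N^2r^3$. The event $\mathcal A$ is decreasing, and on $\mathcal A$ the removal of two points lowers $X_r$ by at most $4C_3s$. The Mecke formula thus gives, for $a\ge0$,
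\[
\frac d{da}\E[e^{aX_r}1_{\mathcal A}]\le\mu\,e^{4C_3sa}\,\E[e^{aX_r}1_{\mathcal A}].
\]
Integrate up to $a=1/(C_3s)$ and apply Markov's inequality. Outside a discarded event, $X_r\lesssim\mu+s^2\lesssim\lambda^2N^2r^3$. For $r>r_0$, a decomposition into cells gives $X_r\lesssim(r/r_0)^3(X_{r_0}+N)$. Summing over dyadic radii proves the first bound.

On $\mathcal A$, the Cauchy-Schwarz inequality gives $\mathcal W^2\lesssim s\ve^2\sum_j|x_1-x_j|^{-2}1(|x_1-x_j|\le3\ell)$. Split the first particle with $P+Q$. Hardy's inequality and Lemma \ref{entropy} bound the $Q$ part, and Bernstein's inequality bounds the $P$ part:
\[
\langle|x_1-x_2|^{-2}1(|x_1-x_2|\le3\ell)\rangle\lap1+\ell K^3\lap N^{3/5}.
\]
Off $\mathcal A$ we use $\mathcal W\le N$. Hence $\langle\mathcal W^2\rangle\lap N^{1/3}N^{-2}N\,N^{3/5}=N^{-1/15}$.
\end{proof}

\subsection{Kinetic energy of the low modes}
\begin{lm}\label{moments}
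For every integer $j\geq 1$, $\E\|\Pi_2u\|_{H^1}^{2j}\lesssim\lambda^j$.
\end{lm}
\begin{proof}
Let $A=\sum_i(D^2\Pi_2)_i$, $X=e^{\beta A/4}$ and $Z_A=\Tr[GX^2]$. It suffices to prove $Z_A\le e^{Cs}$. Indeed, this gives $\langle e^{\beta A/2}\rangle\le e^{Cs}$, hence $\langle A^j\rangle\lesssim(\lambda N)^j$. The claim then follows from the Gamma representation and $K_2^5\le N$.

The states $\varrho_1=XGX/Z_A$ and $\varrho_2=G^{1/2}X^2G^{1/2}/Z_A$ have the same entropy. Write $X^2/Z_A=\sum y_iE_i$ with spectral projections $E_i$. Then $\varrho_2=\sum y_iG^{1/2}E_iG^{1/2}$ and $G=\sum G^{1/2}E_iG^{1/2}$. Joint convexity gives the Hiai-Petz bound \cite{HP}
\begin{equation}\label{hp}
S(\varrho_2|G)\le\sum_iy_i\log y_i\,\Tr[GE_i]=\tfrac\beta2\Tr[\varrho_1A]-\log Z_A .
\end{equation}

Next, $\Tr[\varrho_2H_N]=\Re\,\Tr[\varrho_1X^{-1}H_NX]$. The kinetic energy commutes with $X$. The external potential contributes $O(gN)$, because $\beta K_2^2\le1$.

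In the conjugation of $V_N(x_1-x_2)$ only the factors of $X^{\pm1}$ acting on $x_1,x_2$ matter. They have the form $1+Y_\pm$, where $\|Y_\pm\|\lesssim\beta K_2^2$ and $Y_\pm$ vanishes on the range of $(1-\Pi_2)^{\otimes2}$. Bernstein's inequality gives $\|V_N^{1/2}Y_\pm\|^2\lesssim\beta^2K_2^7\ve\le\ve$. Consequently $\Re\,(1+Y_-)V_N(1+Y_+)\ge-C\ve$. Summing over pairs,
\[
\Tr[\varrho_1H^0]\le\Tr[\varrho_2H_N]+CgN .
\]
Combine this with \eqref{hp} and the variational principle for $H^0-A/2$:
\[
\log Z_A\le\log\Tr\,e^{-\beta(H^0-A/2)}-\log Z+C\beta gN .
\]
The trace is at most $e^{\beta N}Z_{gc}2^{CK_2^3}$, since halving an energy at most doubles the corresponding factor of $Z_{gc}$. As $K_2^3\le s$, Lemma \ref{entropy} completes the proof.
\end{proof}

\section{The commutator computation}\label{s4}
We purify $\Gamma$ and regard it as a unit vector $\Psi$ with values in an auxiliary Hilbert space, which we omit from the notation. For a function $\Xi(x,X)$ let $b(\phi)\Xi=\int\bar\phi(x)\Xi(x,X)dx$ and $b_k=b(e_k)$.

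A \emph{contraction} of $\Psi$ is a vector $b_{k_1}\cdots b_{k_j}\Psi$ with $j\le1002$ and $|k_i|\le K_1$. A non-negative operator acting on the remaining variables has no larger expectation in a contraction than in $\Psi$. So Lemmas \ref{entropy} and \ref{positions} apply to contractions. We denote by $H_n$ the operator \eqref{HN} for $n$ particles, with the same $V_N$ and $g$.

\begin{prop}\label{comm}
For $|k|\le K_1$ there is an operator $c_k$, from $n$ to $n-1$ particles, with $\|c_k\|\lap N^{-1/5}$ and the following property. If $\Theta$ and $\Xi$ are contractions with $n-1$ and $n$ particles, then
\begin{multline*}
\big\langle\Theta,\big((b_k+c_k)H_n-H_{n-1}(b_k+c_k)\big)\Xi\big\rangle=\big\langle\Theta,b\big((k^2+gU)e_k\big)\Xi\big\rangle\\
+g\int\bar e_k(y)\,\overline{(P_y\Theta)(y,X')}\,(P_xP_y\Xi)(y,y,X')\,dy\,dX'+O_*(N^{-1/30}).
\end{multline*}
\end{prop}

\subsection{The corrector}
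Let $\mathfrak g(r)=V_N(r)f(r/\ve)$, so that $\int\mathfrak g=\ve$. For $p\in\R^3$, the operator $L_p=-2\Delta-4ip\cdot\nabla$ has the fundamental solution
\[
E_p(r)=\frac{e^{-ip\cdot r}\cos(|p||r|)}{8\pi|r|},
\]
which is entire in $p$. Define $w_p=\chi(r/\ell)\,(E_p*\mathfrak g)$, and define $\sigma_p$ by $L_pw_p=\mathfrak g-\sigma_p$. Both functions are supported in $|r|\le2\ell$. Since $E_0*\mathfrak g=1-f(\cdot/\ve)$,
\[
V_N(1-w_0)=\mathfrak g,\qquad 0\le w_0\lesssim\frac\ve{|r|+\ve},\qquad|\sigma_0|\lesssim\ve\ell^{-3},\qquad\int\sigma_0=\ve .
\]
From now on $p=(k-q)/2$. For $|q|\le2K$ we have $|p|\ell\ll1$, and the formula for $E_p$ gives
\begin{equation}\label{symb}
|\partial_q^\alpha(w_p-w_0)|\lesssim\ve K^{1-|\alpha|},\qquad|\partial_q^\alpha(\sigma_p-\sigma_0)|\lesssim\ve\ell^{-3}(K\ell)K^{-|\alpha|}.
\end{equation}

Put $w'(r,q)=\chi(q/K)(w_p-w_0)(r)$ and $w=w_0+w'$. We define $c_k$ as the adjoint of the map
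\[
c_k^*\Theta(x,X)=-e_k(x)\sum_{j=1}^{n-1}w(x-x_j,D_j)\Theta(X),
\]
where $D_j$ acts first. By \eqref{symb},
\begin{equation}\label{wprime}
|w'(x-x_j,D_j)\Theta|\lesssim\ve K\,1(|x-x_j|\le2\ell)\;\Lambda*_j|\Theta| .
\end{equation}
Hence $\|c_k\|\lesssim N(\|w_0\|_2+\ve K\ell^{3/2})\lap\ell^{1/2}=N^{-1/5}$.

\subsection{Proof of Proposition \ref{comm}}
We compute $H_n(b_k+c_k)^*\Theta-(b_k+c_k)^*H_{n-1}\Theta$ and pair it with $\Xi$. The terms in which $k^2$ or $gU$ multiplies the corrector are $O_*(\|c_k\|)$. Apart from $(k^2+gU)e_k\Theta$, there remain two-body and three-body terms. We write $V_{xl}=V_N(x-x_l)$ and $V_{jl}=V_N(x_j-x_l)$. We use $\int V_N\lesssim\ve$ and the bounds of Section \ref{s3} throughout.

\medskip\noindent
{\bf The three-body terms.} Multiplication by $w_0(x-x_j)$ commutes with $V_{jl}$. So $w_0$ produces only $\sum_{l\ne j}V_{xl}\,w_0(x-x_j)e_k\Theta$. By the Cauchy-Schwarz inequality its contribution is
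\[
\lesssim N\langle V_N\rangle_\Xi^{1/2}\big(\ve\langle\mathcal W^2\rangle_\Theta\big)^{1/2}\lap N^{-1/30}.
\]

Write $w'_j=w'(x-x_j,D_j)$. For each pair $j\ne l$ it produces $V_{xl}w_j'\Theta$, $V_{jl}w_j'\Theta$ and $w_j'V_{jl}\Theta$. In the first two we put $V_N^{1/2}$ on each side and use \eqref{wprime}. Each is bounded by
\[
C\langle V_N\rangle_\Xi^{1/2}\,\ve K\,\big(\ve\ell^3\langle\Lambda\rangle_\Theta\big)^{1/2}\lap N^{-2}K\ell^{3/2}.
\]
The third is at most a constant times
\[
\ve K\int1(|x-y|\le2\ell)\,\Lambda(y-y')V_N(y'-x_l)\,|\Theta(y',\cdot)|\,|\Xi(x,y,\cdot)|
\lesssim\ve K\big(\ell^3\langle V_N\rangle_\Theta\big)^{1/2}\big(\ve\langle\Lambda\rangle_\Xi\big)^{1/2},
\]
which obeys the same bound. The sum over $j,l$ is $O_*(K\ell^{3/2})=O_*(N^{-4/15})$.

\medskip\noindent
{\bf The two-body terms.} With $r=x-y$ we have
\[
(-\Delta_x-\Delta_y-k^2-q^2)\big[e_k(x)e_q(y)w(r)\big]=e_k(x)e_q(y)L_pw(r).
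\]
By symmetry, the two-body terms therefore sum to $(n-1)\langle e_k\,\mathcal R(x-y,D_y)\Theta,\Xi\rangle$, where
\begin{align*}
\mathcal R&=V_N(1-w)-L_pw\\
&=\sigma_0+\chi(q/K)(\sigma_p-\sigma_0)-V_Nw'+(1-\chi(q/K))\,4ip\cdot\nabla w_0 .
\end{align*}
By \eqref{symb}, the second term contributes $O(gK\ell\langle\Lambda_\ell\rangle_\Xi^{1/2})=O_*(N^{-1/15})$. The third contributes $O(gK\ve^{1/2}\langle V_N\rangle_\Xi^{1/2})=O_*(N^{-2/3})$.

In the fourth term, $\Theta'=(k-D_y)Q_y\Theta$ has norm $O_*(1)$ by Lemma \ref{entropy}. Integration by parts in $x$ bounds its contribution by
\[
CN\int w_0(x-y)\,|\Theta'|\,|\nabla_x(\bar e_k\Xi)| .
\]
The part $Q_x\Xi$ gives $O_*(N\|w_0\|_2)=O_*(N^{-1/5})$. The part $P_x\Xi$ gives $O(NK\|w_0\|_1\langle\Lambda\rangle_\Xi^{1/2})=O_*(K\ell^2)$.

\medskip\noindent
{\bf The main term.} It remains to study $\langle e_k\,\delta_\ell(x-y)\Theta,\Xi\rangle$, where $\delta_\ell=\sigma_0/\ve$ has integral one and $|\delta_\ell|\lesssim\Lambda_\ell$. Its prefactor is $(n-1)\ve=g(1+O(1/N))$.

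We use the following observation. Suppose that
\[
|F(z_0,z_1,X')|\lesssim\Lambda_r(z_0-z_1)\,|\Theta(z_i,X')|,\qquad i\in\{0,1\},\quad r\ge\ell,
\]
and that $\Xi'$ is symmetric in the variables $(z_1,X')$. Then
\begin{equation}\label{symm}
|\langle F,\Xi'\rangle|\lap(1+N^{-1}\ell^{-3})^{1/2}\|\Xi'\|\lap N^{1/10}\|\Xi'\| .
\end{equation}
To see this, average $F$ over the $n-1$ choices of $z_1$ and expand the squared norm. The diagonal terms give $O(N^{-1}\ell^{-3})$. An off-diagonal term is bounded by $C\langle\Lambda_r*\Lambda_r\rangle_\Theta$ if $i=1$. If $i=0$ it is bounded by $C\langle\Lambda_r\rangle_\Theta$, by the Cauchy-Schwarz inequality.

Now write $\Xi=P_xP_y\Xi+Q_x\Xi+P_xQ_y\Xi$, and note that $\|Q_x\Xi\|=\|Q_y\Xi\|\lap K^{-1}$. To the second term apply \eqref{symm} with $z_0=x$ and $i=1$. In the third, move $P_x$ to the other side and apply \eqref{symm} with $z_0=y$, $i=0$ and $r=1/K$. Both are $O_*(N^{-7/30})$.

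Replacing $\Theta$ by $P_y\Theta$ then costs $O(\|Q_y\Theta\|\langle\Lambda\rangle_\Xi^{1/2})=O_*(K^{-1})$. Finally, for $|x-y|\le2\ell$, the function $\bar e_k(x)(P_xP_y\Xi)(x,y)$ differs from its value at $x=y$ by at most $CK\ell\,(\Lambda*_x\Lambda*_y|\Xi|)(y,y)$. So $\delta_\ell$ may be replaced by the Dirac mass at a cost $O_*(K\ell)=O_*(N^{-1/15})$. The resulting integral is $O_*(1)$, so the factor $1+O(1/N)$ is harmless. \qed

\section{The approximate Liouville equation}\label{s5}
\subsection{Separation of the thermal cloud}
The Husimi measure of $G_0$ is the law of a Gaussian field $\xi$. Its independent coefficients have variances
\[
\nu_k=N^{-1}\big(1+(e^{\beta(k^2+1)}-1)^{-1}\big)\lap\frac{N^{-1/3}}{1+k^2},\qquad|k|\le2K .
\]
Relative entropy decreases under measurements. So by Lemma \ref{entropy} the law of $u$ has entropy $O(s)$ relative to that of $\xi$. Talagrand's inequality \cite{Ta} provides a coupling $u=\xi+h$ with $\E\sum|h_k|^2/\nu_k\lesssim s$. Hence
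\begin{equation}\label{coupling}
u=\xi+h,\qquad\E\|h\|_{H^1}^2\lap1 .
\end{equation}
Each fixed moment of $\|h\|_2\le\|u\|_2+\|\xi\|_2$ is $O_*(1)$. We write $u_2=\Pi_2u$ and $\nu=\E|P\xi(x)|^2$.

\begin{lm}\label{cubic}
Let $|k|\le K_1$, and let $F$ be a monomial of degree at most $2004$ in the $u_q,\bar u_q$. Then
\[
\E\Big|F(u)\int\bar e_k\big[(|Pu|^2-2\nu)Pu-|u_2|^2u_2\big]dx\Big|\lap N^{-1/40}.
\]
\end{lm}
\begin{proof}
With $\xi'=P\xi$ and $h'=Ph$,
\begin{multline*}
(|Pu|^2-2\nu)Pu=(|\xi'|^2-2\nu)\xi'+2(|\xi'|^2-\nu)h'+\xi'^2\bar h'\\
+2\xi'|h'|^2+\bar\xi'h'^2+|h'|^2h'.
\end{multline*}
We have $\sum\nu_q\lap1$ and $\sum\nu_q^2\lap N^{-2/3}$. By Wick's rule, each Fourier coefficient of $(|\xi'|^2-2\nu)\xi'$, $|\xi'|^2-\nu$ and $\xi'^2$ has second moment $O_*(N^{-2/3})$. The last two fields thus have $H^{-1}$ norm $O_*(K^{1/2}N^{-1/3})=O_*(N^{-1/6})$.

Also $\sum\nu_q/(1+q^2)\lap N^{-1/3}$. By Bernstein's inequality from $L^{1/\eta}$ to $L^\infty$, this gives $\|\xi'\|_{W^{-1,\infty}}\lap N^{-1/6}$. Similarly $\|\Pi_2\xi\|_3\lap K_2^{1/2}N^{-1/6}$. By Gaussian hypercontractivity, all these bounds hold in every fixed moment.

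The terms quadratic in $\xi'$ are paired with $\bar e_kh'$ or $\bar e_k\bar h'$ in $H^1$. The terms linear in $\xi'$ are paired with functions whose $W^{1,1}$ norm is $O_*(\|h\|_2\|h\|_{H^1})$. For the last term, $h'-u_2=(P-\Pi_2)h-\Pi_2\xi$, and the Sobolev inequality gives
\[
\|(P-\Pi_2)h\|_3\lesssim K_2^{-1/4}\|h\|_2^{1/4}\|h\|_{H^1}^{3/4},\qquad\|h'\|_3^2\lesssim\|h\|_2\|h\|_{H^1}.
\]
Altogether the variable in the statement is at most $N^{-1/40}(1+\|h\|_{H^1})^{7/4}Y$, where each fixed moment of $Y$ is $O_*(1)$. H\"older's inequality with exponents $8/7$ and $8$, and \eqref{coupling}, finish the proof.
\end{proof}

\begin{lm}\label{cloud}
The normalized one-particle density matrix $\gamma$ of an admissible state satisfies
\[
\Tr\big|\gamma-\gamma_N^{th}-\E|Iu\rangle\langle Iu|\big|\lesssim\lambda/K_0 .
\]
\end{lm}
\begin{proof}
By Lemma \ref{entropy}, restricting $\gamma$ to the modes $|k|\le2K$ costs $O_*(K^{-1})$ in trace norm. On these modes $\gamma=\E|u\rangle\langle u|-N^{-1}$. The operator $\E|\xi\rangle\langle\xi|-N^{-1}$, on the same modes, differs from $\gamma_N^{th}$ by $O(T/N)$ in trace norm.

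By Bessel's inequality $\|\E[\xi\bar h_k]\|_2^2\le\max_q\nu_q\,\E|h_k|^2$. Therefore
\[
\Tr\big|\E|\xi\rangle\langle h|\big|\le\sum_{|k|\le K_2}\|\E[\xi\bar h_k]\|_2+\E\big[\|\xi\|_2\|(1-\Pi_2)h\|_2\big]\lap N^{-1/6}K_2^{1/2}+K_2^{-1}.
\]
Finally $h-Iu=(1-\Pi_2)h-\Pi_2\xi+(\Pi_2-I)u$. By \eqref{coupling} and Lemma \ref{moments}, $\E\|h-Iu\|_2^2\lesssim\lambda/K_0^2$. Since $\E\|Iu\|_2^2\lesssim1$, the claim follows when $\eta$ is small.
\end{proof}

\subsection{The equation}
Let $u(t)$ be the Husimi field of $e^{-itH_N}\Gamma e^{itH_N}$. Only its law at each fixed time is used. We denote by $dF$ the real differential of $F$, and we set
\[
\mathbf b(u)=-i\,\Pi_1\big(-\Delta u_2+gUu_2+g|u_2|^2u_2\big).
\]

\begin{prop}\label{liouville}
Let $F=\bar u_{k'_1}\cdots\bar u_{k'_j}u_{k_1}\cdots u_{k_j}$, where $j\le1002$ and all momenta have length at most $K_1$. There is a $C^1$ function $\mathcal J(t)$ such that, uniformly in $t$,
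\[
\mathcal J(t)=\E F(u(t))+O_*(N^{-1/40}),\qquad\mathcal J'(t)=\E\big[dF(u(t))\cdot\mathbf b(u(t))\big]+O_*(N^{-1/40}).
\]
\end{prop}
\begin{proof}
Let $\Psi_t=e^{-itH_N}\Psi$ and
\[
\Theta=\prod_ib_{k_i'}\Psi_t,\qquad\Theta'=\prod_ib_{k_i}\Psi_t,\qquad\Xi_i=\prod_{l\ne i}b_{k_l}\Psi_t,\qquad\Xi_i'=\prod_{l\ne i}b_{k'_l}\Psi_t .
\]
We take
\[
\mathcal J=\langle\Theta,\Theta'\rangle+\sum_i\langle\Theta,c_{k_i}\Xi_i\rangle+\sum_i\langle c_{k_i'}\Xi_i',\Theta'\rangle .
\]
The first assertion follows from $\|c_k\|\lap N^{-1/5}$ and $\langle\Theta,\Theta'\rangle=\E F+O(1/N)$.

We omit the particle number from $H_n$. A direct computation gives
\[
(i\partial_t-H)\Theta'=\sum_i(b_{k_i}H-Hb_{k_i})\Xi_i+O_*(N^{-1})
\]
in norm. The remainder comes from the interactions between two contracted variables, each of size $O(\ve^{1/2}\langle V_N\rangle^{1/2})$. Each term of the sum has norm $O(K_1^2+g+N\ve^{1/2}\langle V_N\rangle^{1/2})=O_*(1)$. The same holds for all contractions. Hence
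\[
i\partial_t\langle\Theta,c_{k_i}\Xi_i\rangle=\langle\Theta,(c_{k_i}H-Hc_{k_i})\Xi_i\rangle+O_*(N^{-1/5}).
\]
Up to these errors, $i\mathcal J'$ is thus a sum of $j$ expressions as in Proposition \ref{comm}, minus the complex conjugates of $j$ more.

In the linear term of that proposition we replace $Ue_k$ by $\Pi_2(Ue_k)$, with error $O_*(K_2^{-1})$. Up to a factor $1+O(1/N)$, the integral term is the expectation of a normally ordered operator. Its symbol is
\[
F_i(u)\int\bar e_{k_i}|Pu|^2Pu\,dx,
\]
where $F_i$ is $F$ with the factor $u_{k_i}$ removed. In passing to the Husimi measure, every Wick contraction involving a factor of $F_i$ contributes $O_*(1/N)$. The contractions inside the integral replace $|Pu|^2$ by $|Pu|^2-2\nu_{vac}$, where $\nu_{vac}=N^{-1}\sum_q\chi(q/K)^2$.

By Lemma \ref{cubic}, the integral term therefore equals
\[
\E\Big[F_i\int\bar e_{k_i}|u_2|^2u_2\Big]+2(\nu-\nu_{vac})\,\E F+O_*(N^{-1/40}).
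\]
The number $\nu-\nu_{vac}$ is real. It occurs $j$ times with each sign, so it cancels.
\end{proof}

\section{Transport of the modulated energy}\label{s6}
For $y\in H^1(\T^3)$ put
\[
M_\tau(y)=\int\big|(\hbar D-\tfrac12v(\tau))y\big|^2+\frac12\int\big(|y|^2-\rho(\tau)\big)^2 .
\]

\begin{prop}\label{gronwall}
If $\eta$ is small enough, then for every admissible state and every $\tau\in[0,\tau_*]$,
\[
\E M_\tau(Iu(\hbar\tau))\lesssim\E M_0(Iu(0))+\hbar^2 .
\]
\end{prop}

\subsection{The truncated flow}
Let $\Phi_t$ be the flow, on the range of $\Pi_1$, of
\[
\dot z=i\Delta z+\mathbf n(z),\qquad\mathbf n(z)=-ig\,\Pi_1\big((U+|z|^2)z\big).
\]
Let $\delta=K_0^{-1/100}$ and $\omega=K_0^{-1/300}$. Iterating Duhamel's formula gives $\Phi_t=\sum_{n\ge0}\Phi_t^{(n)}$. Here $\Phi_t^{(n)}$ is of order $n$ in $\mathbf n$, and is a polynomial of degree at most $2n+1$ in $z,\bar z$.

\begin{lm}\label{flow}
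Let $\|z\|_{H^1}\le\lambda$ and $0\le t\le\delta$. Then
\begin{equation}\label{picard}
\|\Phi_t^{(n)}z\|_{H^1}\lesssim\lambda\omega^n,\qquad\|d\Phi_t^{(n)}(z)\cdot\zeta\|_{H^{-1/40}}\lesssim\omega^n\|\zeta\|_{H^{-1/40}},
\end{equation}
uniformly in $n$. If $0\le\tau\le\tau+t/\hbar\le\tau_*$, then also
\begin{equation}\label{almost}
M_{\tau+t/\hbar}(I\Phi_tz)\le e^{Ct/\hbar}\big(M_\tau(Iz)+C\hbar t\|z\|_2^2\big)+K_0^{-1/30}.
\end{equation}
\end{lm}
\begin{proof}
Bourgain and Demeter \cite{BD} proved that if $\phi$ has frequencies at most $L$, then $\|e^{it\Delta}\phi\|_{L^{10/3}([0,1]\times\T^3)}\le C_\epsilon L^\epsilon\|\phi\|_2$ for every $\epsilon>0$. Bernstein's inequality from $L^{10/3}$ to $L^\infty$ costs $L^{9/10}$. Hence the norm
\[
\|y\|_Y=\|y\|_{L^\infty([0,\delta];H^1)}+\|y\|_{L^{10/3}([0,\delta];C^{1/20})}
\]
satisfies $\|e^{it\Delta}\phi\|_Y\lesssim\|\phi\|_{H^1}$. By Minkowski's inequality, the Duhamel operator maps $L^1H^1$ to $Y$.

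The Leibniz rule gives $\|y_1y_2y_3\|_{L^1H^1}\lesssim\delta^{2/5}\prod\|y_i\|_Y$. Each of the at most $C^n$ terms of $\Phi^{(n)}z$ thus has $Y$ norm at most $C\lambda(C\delta^{2/5}g\lambda^2)^n$. For small $\eta$ this proves the first bound in \eqref{picard}, and it shows that $\|\Phi z\|_Y\lesssim\lambda$. The second bound follows in the same way, because multiplication by a $C^{1/20}$ function is bounded on $H^{-1/40}$.

Write $z_t=\Phi_tz$ and $y=Iz_t$. Since $I\Pi_1=I$,
\[
i\partial_ty=-\Delta y+g(U+|y|^2)y+gR,\qquad R=[I,U]z_t+I(|z_t|^2z_t)-|y|^2y .
\]
For $a\in C^{1/20}$, both $\|[I,a]\|_{L^2\to L^2}$ and $\|Ia-a\|_\infty$ are $O(K_0^{-1/20}\|a\|_{C^{1/20}})$. Expanding $\nabla R$ by the Leibniz rule, we get
\[
\|R\|_{H^1}\lesssim K_0^{-1/20}\big(1+\|z_t\|_{C^{1/20}}^2\big)\|z_t\|_{H^1}.
\]
So $\|R\|_{L^1H^1}\lesssim K_0^{-1/20}\lambda^3$. The differential of $M_\tau$ at $y$ has norm $O(\lambda^3)$ on $H^1$, and $\Phi_t$ conserves the $L^2$ norm. Now \eqref{mod} and Gronwall's lemma give \eqref{almost}.
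\end{proof}

\subsection{Proof of Proposition \ref{gronwall}}
Fix $t_0\ge0$ and $0<t_1\le\delta$ with $t_0+t_1\le\hbar\tau_*$. Let $F(z)=M_{(t_0+t_1)/\hbar}(Iz)$, and expand $F\circ\Phi_t=\sum_nF_t^{(n)}$ in powers of $\mathbf n$. Each $F_t^{(n)}$ is a polynomial of degree at most $2n+4$, invariant under $z\mapsto e^{i\alpha}z$. The backward equation of the flow reads, order by order,
\begin{equation}\label{backward}
\partial_tF_t^{(n)}=dF_t^{(n)}\cdot i\Delta z+dF_t^{(n-1)}\cdot\mathbf n(z).
\end{equation}
For $\|z\|_{H^1}\le\lambda$ and $t\le\delta$, the bounds \eqref{picard} give
\begin{equation}\label{Fn}
|F_t^{(n)}(z)|\lesssim\lambda^4(C\omega)^n,\qquad|dF_t^{(n)}(z)\cdot\zeta|\lesssim K_0^2\lambda^3(C\omega)^n\|\zeta\|_{H^{-1/40}} .
\end{equation}

Let $\widetilde F_t=\sum_{n\le1000}F_t^{(n)}$. It is a combination of $O_*(1)$ monomials as in Proposition \ref{liouville}. Its coefficients and their time derivatives are $O_*(1)$. Apply that proposition to each monomial of $\widetilde F_{t_1-t}$ and integrate in time. With $z=\Pi_1u$, \eqref{backward} yields
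\begin{multline}\label{step}
\E F(z(t_0+t_1))-\E\widetilde F_{t_1}(z(t_0))\\
=\int_0^{t_1}\E\Big[d\widetilde F_{t_1-t}\cdot\big(\mathbf b(u)-i\Delta z-\mathbf n(z)\big)+dF^{(1000)}_{t_1-t}\cdot\mathbf n(z)\Big]dt+O_*(N^{-1/40}),
\end{multline}
where the integrand is evaluated at time $t_0+t$.

By Lemma \ref{moments}, the event $\|u_2\|_{H^1}>\lambda$ has probability $O(N^{-j})$ for every $j$. It contributes $O(N^{-1})$ to any of these expectations. On its complement, $\|\mathbf n(z)\|_2\lesssim g\lambda^3$. Moreover,
\[
\|\mathbf b(u)-i\Delta z-\mathbf n(z)\|_{H^{-1/40}}\lesssim g\lambda^3K_1^{-1/40}.
\]
Here we used the embedding $L^p\subset H^{-1/40}$ for $\frac1p=\frac12+\frac1{120}$, H\"older's inequality with two factors in $L^6$, and the bound $\|u_2-z\|_{L^q}\lesssim K_1^{-1/40}\lambda$ for $\frac1q=\frac16+\frac1{120}$.

By \eqref{Fn}, the right side of \eqref{step} is at most
\[
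Cg\lambda^6K_0^2\big(K_1^{-1/40}+K_0^{-10/3}\big)+O_*(N^{-1/40}).
\]
On the same event, $\widetilde F_{t_1}$ differs from $F\circ\Phi_{t_1}$ by $O(\lambda^4K_0^{-10/3})$. We now fix $\eta$ so small that all these errors are $O(K_0^{-1/30})$ and the earlier smallness requirements hold. This choice involves only absolute constants.

Set $\mathcal M(t)=\E M_{t/\hbar}(Iu(t))$. Then \eqref{almost} gives
\[
\mathcal M(t_0+t_1)\le e^{Ct_1/\hbar}\big(\mathcal M(t_0)+C\hbar t_1\big)+CK_0^{-1/30}.
\]
We reach the time $\hbar\tau$ in $O(K_0^{1/100})$ steps. Since $K_0^{1/100-1/30}\le1/g$, the proposition follows. \qed

\subsection{End of the proof of Theorem \ref{main}}
We have $\|\psi\|_{H^j}\lesssim g^{j/2}$ for every $j$. Replacing $\psi$ by the normalization of $\Pi_0\psi$ therefore changes it by $O(N^{-10})$ in $H^2$, and changes $\Gamma_N$ by $O(N^{-9})$ in trace norm. We make this replacement. Then $W$ acts only on the modes $|k|\le K_0$, and it commutes with $I$.

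Let $u^0$ be the Husimi field of the ideal state $Z_0^{-1}e^{-\beta H^0}$, and let $\alpha$ be its zero mode. The Husimi field of $\Gamma_N$ is $Wu^0$, and
\[
IWu^0=-\alpha\psi+y,\qquad y=WI(u^0-\alpha).
\]
By \eqref{ideal}, both $\E(|\alpha|^2-m)^2$ and $\E\|y\|_{H^1}^4$ are $O_*(N^{-2/3})$. For the original $\psi$ we have
\[
M_0(\alpha\psi)\lesssim\hbar^2|\alpha|^2+(|\alpha|^2-m)^2 .
\]
It follows that $\E M_0(Iu)\lesssim\hbar^2$ in the state $\Gamma_N$.

By Lemma \ref{approx}, $\Gamma_N=SS^*$ and there is an admissible state $\Gamma'=S'S'^*$ with $\|S-S'\|_{HS}\lesssim g/\lambda$. We write $\E'$ for the expectation associated with $\Gamma'$.

The function $\min(M_0(Iu),\lambda^{7/4})$ is represented, through the Husimi measurement, by an operator between $0$ and $\lambda^{7/4}$. Its mean in $\Gamma'$ is thus at most twice its mean in $\Gamma_N$, plus $C\lambda^{7/4}(g/\lambda)^2$. Also
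\[
M_0(y)\lesssim1+\|y\|_{H^1}^2+\|y\|_2\|y\|_{H^1}^3 .
\]
So, by Lemma \ref{moments}, removing the truncation in $\Gamma'$ costs $O(N^{-1})$. Hence
\[
\E'M_0(Iu)\lesssim\hbar^2+g^2\lambda^{-1/4}\lesssim\hbar^2 .
\]

Define $\gamma_N^c(\tau)=\E'|Iu(\hbar\tau)\rangle\langle Iu(\hbar\tau)|$. Proposition \ref{gronwall} and Jensen's inequality give \eqref{res2}. The evolutions of $\Gamma_N$ and $\Gamma'$ remain at distance $O(g/\lambda)$ in trace norm. So Lemma \ref{cloud} gives \eqref{res1}. \qed

\appendix
\section{The initial state}\label{sA}
In the canonical ideal gas, the occupation numbers $(n_k)_{k\ne0}$ are independent geometric variables of means $(e^{\beta k^2}-1)^{-1}$, conditioned on $\sum_{k\ne0}n_k\le N$. Before conditioning, this sum has mean $\theta^{3/2}N+O(N^{2/3}\log N)$ and variance $O(N^{4/3})$. The conditioning event thus has probability tending to one. Writing $\langle\cdot\rangle_0$ for the canonical ideal expectation, we obtain
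\begin{equation}\label{ideal}
\begin{gathered}
Z_0\gtrsim\beta Z_{gc},\qquad\langle H^0\rangle_0\lesssim NT,\\
\langle n_k^2\rangle_0\lesssim T^2\quad(k\ne0),\qquad\langle(n_0/N-m)^2\rangle_0\lap N^{-2/3}.
\end{gathered}
\end{equation}

Let $\Psi_{\mathbf n}$ be the vector with occupation numbers $\mathbf n=(n_k)$ in the orthonormal basis $\psi_k=We_k$. It is an eigenvector of $H^W=W^{\otimes N}H^0W^{\otimes N}$, with eigenvalue $E_{\mathbf n}=\sum k^2n_k$. We have
\[
\|H^W-H^0\|\lesssim gN,\qquad|\psi_k|\lesssim1,\qquad|\nabla\psi_k|\lesssim|k|+\sqrt g .
\]
Expanding in the basis and applying the Cauchy-Schwarz inequality gives
\[
\|a(f_1)\cdots a(f_j)\Psi_{\mathbf n}\|^2\le j!\prod_i\sum_kn_k|\langle f_i,\psi_k\rangle|^2 .
\]
We take for $f_i$ Dirac masses or their derivatives. For fixed $j$ this yields
\begin{equation}\label{marg}
\int|\Psi_{\mathbf n}|^2dx_{j+1}\cdots dx_N\lesssim1,\qquad\int|\nabla_1\Psi_{\mathbf n}|^2dx_{j+1}\cdots dx_N\lesssim g+E_{\mathbf n}/N .
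\end{equation}
The same bounds hold with $W$ replaced by the identity.

\begin{lm}\label{approx}
There are Hilbert-Schmidt operators $S,S'$ such that $SS^*=\Gamma_N$, $S'S'^*$ is an admissible state, and $\|S-S'\|_{HS}\lesssim g/\lambda$.
\end{lm}
\begin{proof}
Let $p_{\mathbf n}=e^{-\beta E_{\mathbf n}}/Z_0$ and $S=\Gamma_N^{1/2}$. Let $\ell'=N^{-3/5}$, and define $w_0,\sigma_0$ as in Section \ref{s4}, with $\ell'$ in place of $\ell$. Put $J=\prod_{i<j}(1-w_0(x_i-x_j))$, so that $0\le J\le1$.

For $F\ge0$, expanding the square and using \eqref{marg} gives
\[
\Big\|\sum_{i\ne j}F(x_i-x_j)\Psi_{\mathbf n}\Big\|^2\lesssim N^2\|F\|_2^2+N^4\|F\|_1^2 .
\]
With $|\nabla_i\Psi_{\mathbf n}|$ in place of $\Psi_{\mathbf n}$, the same holds with an extra factor $g+E_{\mathbf n}/N$. The norms we need are bounded, up to constants, as follows:
\[
\begin{array}{c|ccc}
F&w_0&|\nabla w_0|&|\sigma_0|\\\hline
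\|F\|_1&\ve\ell'^2&\ve\ell'&\ve\\
\|F\|_2^2&\ve^2\ell'&\ve&\ve^2\ell'^{-3}
\end{array}
\]
Since $1-J\le\sum_{i<j}w_0(x_i-x_j)$, we get $\|(1-J)\Psi_{\mathbf n}\|\lesssim gN^{-1/5}$.

Next, $(-2\Delta+V_N)(1-w_0)=\sigma_0$. Writing $x_{ij}=x_i-x_j$, we find that $|H_NJ\Psi_{\mathbf n}-JH^0\Psi_{\mathbf n}|$ is bounded pointwise by a constant times
\[
\Big(gN+\sum_{i\ne j}|\sigma_0(x_{ij})|+\sum_{i,j,l\text{ distinct}}|\nabla w_0(x_{ij})||\nabla w_0(x_{il})|\Big)|\Psi_{\mathbf n}|+\sum_{i\ne j}|\nabla w_0(x_{ij})||\nabla_i\Psi_{\mathbf n}| .
\]
For fixed $i$, the triple sum contributes $O(N\|\nabla w_0\|_2^2+N^2\|\nabla w_0\|_1^2)=O(g)$ in norm, again by \eqref{marg}. With the table and \eqref{ideal} we conclude that
\begin{equation}\label{quasi}
\sum_{\mathbf n}p_{\mathbf n}\|(H_N-E_{\mathbf n})J\Psi_{\mathbf n}\|^2\lesssim g^2N^2 .
\end{equation}

Regard $\chi$ as a cutoff on $\R$, and set
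\[
S''=\sum_{\mathbf n}p_{\mathbf n}^{1/2}\,\chi\Big(\frac{H_N-E_{\mathbf n}}{\lambda N}\Big)|\Psi_{\mathbf n}\rangle\langle\Psi_{\mathbf n}| .
\]
By \eqref{quasi} and the spectral theorem, $\|S-S''\|_{HS}\lesssim gN^{-1/5}+g/\lambda\lesssim g/\lambda$.

Write $e^{\beta x/2}\chi(x/\lambda N)=\int\phi(t)e^{itx}dt$. Then $\|\phi\|_1\le e^{Cs}$ and
\[
e^{\beta H_N/2}S''=Z_0^{-1/2}\int\phi(t)\,e^{itH_N}e^{-itH^W}dt .
\]
Therefore $S''S''^*\le e^{Cs}(Z/Z_0)G$. Since $V\ge0$, we have $Z\le e^{C\beta gN}Z_0$. So $S'=S''/\|S''\|_{HS}$ has the required properties.
\end{proof}

\section{The modulated energy identity}\label{sB}
We recall the computation of \cite{Br,LZ} in our normalization. In the time $\tau=t/\hbar$, the Gross-Pitaevskii equation reads
\[
i\hbar\partial_\tau y=-\hbar^2\Delta y+(U+|y|^2)y .
\]
For a smooth solution let $n=|y|^2$ and $j=2\hbar\,\Im(\bar y\nabla y)$. The energy $\mathcal E=\int\hbar^2|\nabla y|^2+Un+n^2/2$ is conserved, and
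\[
\partial_\tau n=-\mathrm{div}\,j,\qquad\partial_\tau j=-4\hbar^2\mathrm{div}\,\Re(\nabla\bar y\otimes\nabla y)+\hbar^2\nabla\Delta n-2n\nabla(U+n).
\]
Moreover,
\[
M_\tau(y)=\mathcal E+\int\Big(\tfrac14|v|^2n-\tfrac12v\cdot j-(U+\rho)n+\tfrac12\rho^2\Big).
\]
Differentiate this expression and use \eqref{euler}. With $\zeta=(\hbar D-v/2)y$ we get
\begin{equation}\label{mod}
\begin{aligned}
\frac d{d\tau}M_\tau(y)&=-2\int\nabla v:\Re(\bar\zeta\otimes\zeta)-\frac12\int(n-\rho)^2\,\mathrm{div}\,v+\frac{\hbar^2}2\int n\,\Delta\,\mathrm{div}\,v\\
&\le CM_\tau(y)+C\hbar^2\|y\|_2^2 .
\end{aligned}
\end{equation}
If the equation has a source, so that $\partial_\tau y$ contains an additional term $r$, the derivative acquires the term $dM_\tau(y)\cdot r$.

\end{document}
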